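\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\e}{\varepsilon}
\newcommand{\sys}{\mathsf{sys}}
\newcommand{\inj}{\mathsf{inj}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\PSL}{\mathrm{PSL}}

\title{On Localization of Eigenfunctions of\\ Large Systole Hyperbolic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the known logarithmic bounds on eigenfunctions of closed hyperbolic surfaces are sharp. On a surface of systole $s\ge1$, an $L^2$-normalized eigenfunction with eigenvalue $\frac14+t^2$, $t\ge 1$, is bounded by $O(\sqrt{t/(s+\log t)})$. The term $\log t$ is B\'erard's bound from 1977, and the term $s$ gives the best general bound in large genus. For almost every genus $g$ we construct a surface with systole at least $\frac14\log g$ and a uniform spectral gap on which this estimate is attained, up to a constant, throughout the range $1\le t\le g^{1/8}$. Hence B\'erard's bound cannot be improved uniformly in the surface. At bounded energy the same eigenfunctions put almost all of their mass on a ball of area $o(g)$, so quantum unique ergodicity in the level aspect, asked about by Le Masson and Sahlsten, fails in a strong form. The construction adapts the tree gluing of Ganguly and Srivastava: we pair the sides of one large polygon without creating short geodesics, and control its eigenfunctions with the Eisenstein series of the modular group.
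\end{abstract}

\section{Introduction}
Let $X$ be a closed oriented hyperbolic surface of genus $g$, and let $\psi$ be a real Laplace eigenfunction with $\|\psi\|_2=1$ and eigenvalue $\lambda=\frac14+t^2$. We call $t$ the \emph{frequency} of $\psi$. We write $\sys(X)$ for the length of the shortest closed geodesic, $\inj(x)$ for the injectivity radius at $x$, and $\lambda_1(X)$ for the first nonzero eigenvalue. The extent to which $\psi$ can concentrate has been studied in two regimes.\\

\noindent 1. {\bf High energy on a fixed surface.} B\'erard \cite{berard} proved $\|\psi\|_\infty=O(\sqrt{t/\log t})$. Hassell and Tacy \cite{ht} obtained the same logarithmic gain for $L^q$ norms, $\|\psi\|_q=O(t^{1/2-2/q}/\sqrt{\log t})$ for $q>6$. On a fixed surface the truth is conjectured to be $O(t^\e)$ \cite{sarnak}, and Iwaniec and Sarnak \cite{is} proved a power saving for Hecke eigenfunctions on arithmetic surfaces. The largest values known on closed surfaces, due to Mili\'cevi\'c \cite{mil}, are of size $t^{o(1)}$. Stronger concentration has been exhibited for approximate eigenfunctions \cite{brooks}, but not for exact ones.\\

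\noindent 2. {\bf Large genus at a fixed energy}, also called the level aspect. Le Masson and Sahlsten \cite{ls} showed that most eigenfunctions equidistribute along sequences of surfaces with a uniform spectral gap and few short geodesics. They asked whether all of them do \cite[Question 1.3]{ls}. For individual eigenfunctions, Gilmore, Le Masson, Sahlsten and Thomas \cite{glst} proved $\|\psi\|_\infty=O_t(1/\sqrt{\log g})$, and similar $L^q$ bounds, for random surfaces and for surfaces of logarithmic systole. In the same setting Thomas \cite{thomas} showed that a set carrying a fixed fraction of the mass has area at least a power of $g$. The large values known in the level aspect for modular forms \cite{templier} still decay like a power of the area after $L^2$ normalization.\\

The two sup norm bounds combine into one inequality with an absolute constant. We recall its proof in Section \ref{sec:ub}.

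\begin{theorem}[\cite{berard,glst}]\label{thm:ub}
There is an absolute constant $C$ such that if $\sys(X)\ge1$ and $t\ge1$, then for all $x\in X$,
$$\psi(x)^2\le \frac{Ct}{\inj(x)+\log t}.$$
\end{theorem}

The proof uses only the geometry of the hyperbolic plane and a count of orbit points, and the bound is far from what is expected of a typical surface. It is natural to ask whether it can be improved, perhaps by a power of $t$ or of $g$, when the systole is large and there is a spectral gap.

For regular graphs the analogous delocalization bound is due to Brooks and Lindenstrauss \cite{bl}. Ganguly and Srivastava \cite{gs} sharpened it and showed that their version is essentially optimal. They observed that a radial eigenvector of a finite tree has about the same mass on every level, and that the leaves of two trees can be paired, without creating short cycles, so that this eigenvector survives. Expanding examples followed in \cite{ags,aw}. To our knowledge no corresponding examples were known for surfaces in either regime. In this paper we construct them for both regimes at once.

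\begin{theorem}\label{thm:main}
There are a constant $c>0$ and a set $\mathcal G$ of positive integers of density one such that, for every $g\in\mathcal G$, there is a closed oriented hyperbolic surface $X$ of genus $g$ and a point $o\in X$ with the following properties.
\begin{enumerate}
\item $\sys(X)\ge\frac14\log g$, $\ \lambda_1(X)\ge c$, and $\inj(o)\ge\log g-O(1)$.
\item For every $\tau\in[1,g^{1/8}]$ there is a normalized eigenfunction $\psi$ with frequency $t\in[\tau,\tau+5/\log g]$ such that
\begin{equation}\label{eqn:peak}
\psi(o)^2=(1+o(1))\,\frac{t\tanh(\pi t)}{2\log(gt)}.
\end{equation}
\end{enumerate}
The error terms are uniform in $\tau$ as $g\to\infty$.
\end{theorem}

The proof appears in Section \ref{sec:lb}. The following consequences are derived in Section \ref{sec:ub}.

\begin{corollary}\label{cor:main}
Let $X$ and $\psi$ be as in Theorem \ref{thm:main}, and let $g\to\infty$.
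\begin{enumerate}
\item If $\tau=g^{1/8}$, then $\|\psi\|_q=\Omega(t^{1/2-2/q}/\sqrt{\log t})$ for all $2\le q\le\infty$. In particular $\|\psi\|_\infty=\Omega(\sqrt{t/\log t})$.
\item If $\tau$ is fixed, then $\|\psi\|_q=\Omega_\tau(1/\sqrt{\log g})$ for all $2\le q\le\infty$.
\item If $\tau$ and $\e\in(0,1)$ are fixed, then a ball about $o$ of area $O(g^\e)$ carries at least $\e-o(1)$ of the mass of $\psi$. A ball about $o$ of area $o(g)$ carries $1-o(1)$ of the mass.
\end{enumerate}
\end{corollary}

By (1), neither B\'erard's bound nor that of Hassell and Tacy can be improved with a constant independent of the surface, even among surfaces of arbitrarily large systole. By (2), the rate in \cite{glst} is optimal for surfaces of logarithmic systole. By (3), the area in Thomas's theorem need not exceed $g^{\e+o(1)}$. Since our surfaces satisfy all the hypotheses of \cite{ls}, (3) also answers the question posed there in the negative, with the indicator of one ball as the test function.

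\begin{remark}[The Constant in the Peak]
Inequality \eqref{eqn:local} below shows that $\psi(x)^2\le(1+o(1))\,t\tanh(\pi t)/(2\,\inj(x))$ on every surface as $\inj(x)\to\infty$. For $t=g^{o(1)}$, \eqref{eqn:peak} attains this including the constant.
\end{remark}

\begin{remark}[Fixed Surfaces]
Our surfaces vary with the frequency; in Corollary \ref{cor:main}(1) the genus is about $t^8$. The results therefore do not contradict the $t^\e$ conjecture, or quantum unique ergodicity, on a fixed surface. They show that a proof of a bound $o(\sqrt{t/\log t})$ must use more about the surface than lower bounds on its systole and spectral gap.
\end{remark}

\begin{remark}[Sources of the Ingredients]
The overall plan is that of \cite{gs}. Surfaces glued from a regular $(12g-6)$-gon are the extremal surfaces of Bavard \cite{bavard}. The passage from cubic graphs to surfaces follows Buser \cite{buser} and Brooks and Makover \cite{bm}, and the control of the systole through products of left and right turn matrices follows Petri and Walker \cite{pw}. That eigenfunctions of a degenerating surface can converge to Eisenstein series is known from work of Wolpert \cite{wolpert} and Ji \cite{ji}; degenerating cone points were studied by Judge \cite{judge}. We need a version that is uniform for polynomially large frequencies, and obtain it from the truncated Laplacian of Lax and Phillips and Colin de Verdi\`ere \cite{lp,cdv}. Varying a parameter to avoid unwanted eigenvalues is in the spirit of Hassell \cite{hassell}.
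\end{remark}

\subsection{From trees to polygons}
Here is an informal description of the construction. A radial eigenfunction of the hyperbolic plane, like one of a tree, has about the same mass on every annulus of unit width. If it is cut off at radius $\log g$ and normalized, its square at the center is of order $t/\log g$. So we would like to close up a ball of radius $\log g$ into a surface while disturbing this function as little as possible.

In \cite{gs} the eigenvector is made to vanish on the glued leaves, and the rest of the graph is attached where it vanishes. Unique continuation rules this out on a surface. We replace the ball by a regular polygon with $N=12g-6$ sides and use eigenfunctions having all the symmetries of the polygon. These are Neumann eigenfunctions of one thin triangle, and they survive \emph{every} pairing of the sides. We are then free to choose the pairing to obtain a large systole and a spectral gap.

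The boundary of the polygon is not a circle, so it scatters radial waves, and at high frequency most of the mass could be trapped near it. This is where arithmetic enters. If the angles of the polygon are $2\pi/3$, the thin triangle is very close to half of the modular fundamental domain. The scattered wave is then very close to an Eisenstein series, and a classical bound on $\zeta'/\zeta$ shows that the mass near the boundary is only that of $O(\log t)$ annuli.

\section{Upper Bound}\label{sec:ub}
This section is standard. It records the facts about radial functions that we need later. Let $\varphi_t(r)=P_{-1/2+it}(\cosh r)$ be the radial eigenfunction of $\Hh$ with frequency $t>0$ and $\varphi_t(0)=1$. For $r>0$ it has the classical expansion
\begin{equation}\label{eqn:hc}
\varphi_t(r)=2\,\mathrm{Re}\Big(\cc(t)e^{(it-1/2)r}\sum_{n\ge0}\frac{(\frac12)_n(\frac12-it)_n}{n!\,(1-it)_n}e^{-2nr}\Big),\qquad \cc(t)=\frac{\Gamma(it)}{\sqrt\pi\,\Gamma(\frac12+it)}.
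\end{equation}
Here $|\cc(t)|^{-2}=\pi t\tanh(\pi t)$. Let $\omega(t)$ be a continuous argument of $\cc(t)$. By Stirling's formula, $\omega'(t)=O(1)$ for $t\ge\frac12$.

\begin{lemma}[Radial Eigenfunctions]\label{lem:radial}
For all $t,r>0$ we have $\varphi_t(r)^2\sinh r\le2|\cc(t)|^2$. For $t\ge1$ and $\rho\ge0$, the integral of $\varphi_t^2$ over a ball of radius $\rho$ about the origin is
$$2\pi|\cc(t)|^2\,(\rho+O(1)).$$
\end{lemma}
\begin{proof}
The $n$th coefficient in \eqref{eqn:hc} has modulus at most $(\frac12)_n/n!$. So the sum has modulus at most $(1-e^{-2r})^{-1/2}$, which gives the first claim. For $r\ge1$ the sum is $1+O(e^{-2r})$, so
$$\varphi_t(r)^2\sinh r=2|\cc(t)|^2\big(\cos^2(tr+\omega(t))+O(e^{-2r})\big).$$
Integrate against $2\pi\,dr$, using the first claim for $r\le1$.
\end{proof}

The average of an eigenfunction $\psi$ over the circle of radius $r<\inj(x)$ about $x$ is $\psi(x)\varphi_t(r)$. By Jensen's inequality and Lemma \ref{lem:radial}, for $t\ge1$ and $\rho\le\inj(x)$,
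\begin{equation}\label{eqn:local}
1\ge\int_{B(x,\rho)}\psi^2\ge\psi(x)^2\,\frac{2(\rho-O(1))}{t\tanh(\pi t)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:ub}]
In view of \eqref{eqn:local}, it suffices to prove $\psi(x)^2=O(t/\ell)$ with $\ell=1+\log t$. Fix an even Schwartz function $b\ge0$ with $b(0)=1$ whose Fourier transform is supported in $[-\frac12,\frac12]$. Put $h(s)=\big(b(\ell(s-t))+b(\ell(s+t))\big)^2$. Then $h\ge0$ on $\R\cup i\R$ and $h(t)\ge1$. Writing $X=\Gamma\backslash\Hh$, the pre-trace formula \cite{iwaniec} gives
$$\psi(x)^2\le\sum_{\gamma\in\Gamma}k(\dist(x,\gamma x)),\qquad k(r)=\frac1{2\pi}\int_0^\infty h(s)\varphi_s(r)\,s\tanh(\pi s)\,ds,$$
and $k$ is supported in $[0,\ell]$. We have $k(0)=O(t/\ell)$, and Lemma \ref{lem:radial} gives $k(r)=O(\sqrt t\,e^{-r/2}/\ell)$ for $r\ge1$. Since $\sys(X)\ge1$, the orbit of $x$ is $1$-separated and has $O(e^r)$ points within distance $r$. The terms with $\gamma\ne1$ thus contribute $O(\sqrt t\,e^{\ell/2}/\ell)=O(t/\ell)$.
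\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}, given Theorem \ref{thm:main}]
The formula $\varphi_t(r)=\frac1{2\pi}\int_0^{2\pi}(\cosh r+\sinh r\cos\alpha)^{-1/2+it}d\alpha$ shows that $\varphi_t\ge\frac12$ on a ball of radius $\Omega(1/t)$. Averaging over circles about $o$ gives $\|\psi\|_q=\Omega(t^{-2/q}|\psi(o)|)$, and (1) and (2) follow from \eqref{eqn:peak}. For (3), apply \eqref{eqn:local} at $o$ with $\rho=\e\log g$ and with $\rho=\log g-\sqrt{\log g}$.
\end{proof}

\section{Lower Bound}\label{sec:lb}
In this section we prove Theorem \ref{thm:main}. Let $N=12g-6$, and let $P_N$ be the regular hyperbolic $N$-gon with angles $2\pi/3$ and center $o$. Its axes of symmetry cut it into $2N$ copies of a triangle $\T_N$ with angles $\pi/N$, $\pi/2$, $\pi/3$. We call these copies \emph{tiles}. The first ingredient is the analogue of the pairing of trees in \cite{gs}.

\begin{lemma}[Pairing of Sides]\label{lem:pairing}
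There is $c>0$ such that for all sufficiently large $g$, the sides of $P_N$ can be glued in pairs to form a closed oriented hyperbolic surface $X$ of genus $g$ with $\sys(X)\ge\frac14\log g$ and $\lambda_1(X)\ge c$.
\end{lemma}

The proof is postponed to Section \ref{sec:pairing}. Whatever the pairing, adjacent tiles of $X$ are mirror images, so there is a continuous folding map $X\to\T_N$ that is an isometry on each tile. The pullback of a Neumann eigenfunction of $\T_N$ lies in $H^1(X)$ and satisfies the weak eigenvalue equation, as one sees by summing over the tiles. It is therefore a smooth eigenfunction of $X$. It remains to find suitable Neumann eigenfunctions of $\T_N$.\\

\noindent{\em Coordinates.} Put $\kappa=2\pi/N$, and parametrize the Poincar\'e disk centered at $o$ by $e^{i\kappa(x+iy)}$ with $y>0$. The metric and the distance $r$ from $o$ are given by
$$\frac{\kappa^2(dx^2+dy^2)}{\sinh^2(\kappa y)},\qquad e^{-r}=\tanh(\pi y/N).$$
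The curves $\cosh(\kappa y)=A\cos(\kappa x)$ with $A>1$ are geodesics. Such a curve meets $x=0$ at a right angle, and meets $x=\frac12$ at angle $\pi/3$ when $A^{-2}=1-4\sin^2(\kappa/2)$. Hence
$$\T_N=\{0\le x\le\tfrac12,\ y\ge\eta_N(x)\},\qquad\cosh(\kappa\eta_N(x))=\frac{\cos(\kappa x)}{\sqrt{1-4\sin^2(\kappa/2)}}.$$
Expanding in $\kappa^2$ gives $\eta_N=\sqrt{1-x^2}+O(N^{-2})$ in $C^1[0,\frac12]$. The limiting triangle
$$F=\{0\le x\le\tfrac12,\ y\ge\sqrt{1-x^2}\}$$
is half of the fundamental domain of $\PSL_2(\Z)$. The region $y>2$ of $P_N$ is a ball $B(o,\rho_N)$ with $\rho_N=\log N+O(1)$. It is embedded in $X$, so $\inj(o)\ge\log g-O(1)$.

Fix a smooth $\chi$ equal to $1$ for $y\le1$ and to $0$ for $y\ge\frac32$. We identify $F$ with $\T_N\setminus\{o\}$ through
$$\Phi_N(x,y)=\big(x,\ y+\chi(y)(\eta_N(x)-\sqrt{1-x^2})\big).$$
The Dirichlet form and the area measure of $\T_N$ become $\int_FA_N\nabla u\cdot\nabla v\,dxdy$ and $m_N\,dxdy$. For $y\ge\frac32$ we have $A_N=I$ and $m_N=\kappa^2/\sinh^2(\kappa y)$. Since $0\le s^{-2}-\sinh^{-2}s\le\frac13$, on all of $F$ we have
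\begin{equation}\label{eqn:close}
A_N=I+O(N^{-2}),\qquad m_N=y^{-2}+O(N^{-2}).
\end{equation}
We set $A_\infty=I$ and $m_\infty=y^{-2}$. Integrals over $F$ are with respect to $dxdy$.\\

\noindent{\em Truncation.} For a function $u$ on $F$ and $y\ge\frac32$, let $\bar u(y)=2\int_0^{1/2}u(x,y)\,dx$ be its \emph{constant term}. Let $\Pi u$ equal $u$ for $y\le2$ and $u-\bar u$ for $y>2$. Let $\V$ be the Hilbert space of functions $u$ that are $H^1$ on bounded parts of $F$, have $\bar u$ constant on $[2,\infty)$, and have finite norm
$$\|u\|^2=\int_F|\nabla u|^2+\int_Fy^{-2}(\Pi u)^2.$$
Let $\V_0=\{u\in\V:\bar u(2)=0\}$. With $\lambda=\frac14+t^2$, define on $\V$ the forms
$$B_N(u,v)=\int_FA_N\nabla u\cdot\nabla v-\lambda\int_Fm_N\,\Pi u\,\Pi v.$$
The Poincar\'e inequality in $x$ gives $\int_F(\Pi u)^2=O(\|u\|^2)$. So \eqref{eqn:close} implies, for $t\ge1$,
\begin{equation}\label{eqn:forms}
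|B_N(u,v)-B_\infty(u,v)|=O(t^2N^{-2})\,\|u\|\,\|v\|.
\end{equation}

The form $\int_F|\nabla u|^2$ on $\V_0$, relative to $\int_Fy^{-2}u^2$, defines the truncated Laplacian of \cite{lp,cdv}. It has discrete spectrum, with $O(\Lambda)$ eigenvalues below $\Lambda\ge1$. To see this, impose Neumann conditions along $y=2,4,8,\dots$. The bottom piece contributes $O(\Lambda)$ eigenvalues. On the rectangle $2^j\le y\le2^{j+1}$ only nonconstant modes in $x$ occur and the weight is at most $4^{-j}$, so it contributes $O(2^{-j}\Lambda)$. Let $\Sigma$ be the set of $\sigma\ge\frac12$ such that $\frac14+\sigma^2$ is an eigenvalue. This set does not depend on $N$.

For the rest of the section, let $M$ be the power of two with $M\le N<2M$, and put
$$T=M^{1/8},\qquad\delta=T^{-3}.$$
Thus $N^{-2}\le T^{-16}$, and $\Sigma$ has $O(T^2)$ elements below $T+1$.

The second ingredient describes how the bottom of $F$ reflects a radial wave. Let $\xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$, and let $\theta(t)$ be a continuous argument of $\xi(1+2it)$.

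\begin{lemma}[Eisenstein Series]\label{lem:eis}
Uniformly for $\frac12\le t\le T+1$ we have $\theta'(t)=\log t+o(\log T)$. For $1\le t\le T$, put $\alpha_t(y)=\sqrt y\cos(t\log y+\theta(t))$. There is $E_t\in\V$ with $\bar E_t(2)=\alpha_t(2)$ such that
\begin{enumerate}
\item $B_\infty(E_t,v)=\frac12\alpha_t'(2)\,\bar v(2)$ for all $v\in\V$,
\item $\int_Fy^{-2}(\Pi E_t)^2=\frac14\theta'(t)+O(1)$, and $\|E_t\|=O(T^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Stirling's formula gives $\theta'(t)=\log t+2\,\mathrm{Re}\frac{\zeta'}{\zeta}(1+2it)+O(1)$. The first claim follows from the bound $\frac{\zeta'}\zeta(1+iu)=O(\log u/\log\log u)$ for large $u$ \cite[Theorem 5.17]{titchmarsh}.

We use the following facts about the Eisenstein series $E(z,\frac12+it)$ of $\PSL_2(\Z)$; see \cite[Chapters 3 and 6]{iwaniec}. It is an eigenfunction with eigenvalue $\lambda$, invariant under the reflections in the sides of $F$. Its constant term is $y^{1/2+it}+e^{-2i\theta(t)}y^{1/2-it}$, and the remainder decays exponentially in $y$. By the functional equation, $\frac12e^{i\theta(t)}E(z,\frac12+it)$ is real, and its constant term is $\alpha_t$. Let $E_t$ be this function with its constant term replaced by the number $\alpha_t(2)$ for $y>2$.

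Apply Green's formula on $y<2$, and to the nonconstant part on $y>2$. The only boundary term that does not vanish or cancel is the one in (1). The Maass--Selberg relation states that the integral of $|\Pi E(z,\frac12+it)|^2$ over the modular surface is $2\log2+2\theta'(t)+O(1/t)$. Dividing by $8$ gives the first part of (2). Taking $v=E_t$ in (1) then bounds $\int_F|\nabla E_t|^2$ by $O(T^2\log T)$, which gives the second part.
\end{proof}

Away from $\Sigma$, this solution persists when $F$ is replaced by $\T_N$.

\begin{lemma}[Stability]\label{lem:stable}
Suppose $N$ is large, $1\le t\le T$ and $\dist(t,\Sigma)\ge\delta$. There are $u_t\in\V$ and $D(t)\in\R$, depending continuously on $t$, such that $\bar u_t(2)=\alpha_t(2)$ and
\begin{enumerate}
\item $B_N(u_t,v)=\frac12D(t)\,\bar v(2)$ for all $v\in\V$,
\item $D(t)=\alpha_t'(2)+O(T^{-5})$,
\item $\int_Fm_N(\Pi u_t)^2=\frac14\theta'(t)+O(1)$.
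\end{enumerate}
\end{lemma}
\begin{proof}
Every eigenvalue $\mu$ of the truncated Laplacian satisfies $|\mu-\lambda|\ge\delta$. Expanding in its eigenfunctions, the operator representing $B_\infty$ on $\V_0$ has an inverse of norm
$$\sup_\mu\frac{1+\mu}{|\mu-\lambda|}=O(T^2/\delta)=O(T^5).$$
By \eqref{eqn:forms}, $B_N-B_\infty$ has norm $O(T^{-14})$. So $B_N$ is also invertible on $\V_0$, with inverse of norm $O(T^5)$. Hence there is a unique $u_t\in\V$ with $\bar u_t(2)=\alpha_t(2)$ and $B_N(u_t,\cdot)=0$ on $\V_0$. It is continuous in $t$ because $B_N$ and $\alpha_t(2)$ are. Since $\V=\V_0\oplus\R1$, (1) holds with $D(t)=2B_N(u_t,1)$.

The difference $w=u_t-E_t$ lies in $\V_0$, and on $\V_0$ it satisfies $B_N(w,\cdot)=(B_\infty-B_N)(E_t,\cdot)$. Therefore $\|w\|=O(T^5\cdot T^{-14}\cdot T^2)=O(T^{-7})$. Now
$$\tfrac12\big(D(t)-\alpha_t'(2)\big)=B_N(w,1)+(B_N-B_\infty)(E_t,1)=O(T^{-5}),$$
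which is (2). Finally, \eqref{eqn:close} and the bounds on $\|w\|$ and $\|E_t\|$ show that $\int_Fm_N(\Pi u_t)^2$ differs from $\int_Fy^{-2}(\Pi E_t)^2$ by $O(T^{-5})$, which gives (3).
\end{proof}

We will obtain an eigenfunction by continuing the constant term of $u_t$ to the center of the polygon as a radial eigenfunction. This is possible when the total phase
$$\Theta_N(t)=t\log(N/\pi)+\theta(t)+\omega(t)$$
is close to a multiple of $\pi$. By Lemma \ref{lem:eis},
\begin{equation}\label{eqn:speed}
\Theta_N'(t)=(1+o(1))\log(Nt)\qquad(\tfrac12\le t\le T+1).
\end{equation}
We need the resulting frequencies to avoid $\Sigma$. Call $N$ \emph{good} if $\dist(\Theta_N(\sigma),\pi\Z)>\delta\log^2M$ for every $\sigma\in\Sigma$ with $\sigma\le T+1$.

\begin{lemma}[Most Polygons are Good]\label{lem:good}
All but $o(M)$ of the integers $N\in[M,2M)$ are good.
\end{lemma}
\begin{proof}
Fix $\sigma$. As $N$ runs through $[M,2M)$, the quantity $\Theta_N(\sigma)=\sigma\log N+\mathrm{const}$ increases in steps comparable to $\sigma/M$ and comes near $O(\sigma)$ multiples of $\pi$. It is within $\delta\log^2M$ of a given multiple for $O(1+M\delta\log^2M/\sigma)$ values of $N$. So $\sigma$ excludes $O(T+M\delta\log^2M)$ values. Summing over $O(T^2)$ choices of $\sigma$ gives $O(T^3+M\log^2M/T)=o(M)$.
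\end{proof}

With these lemmas in hand we can prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal G$ consist of the sufficiently large $g$ for which $N=12g-6$ is good. It has density one by Lemma \ref{lem:good}. Let $X$ be given by Lemma \ref{lem:pairing}. Then (1) holds, and we turn to (2).

Let $\tau\in[1,g^{1/8}]$, and note that $g^{1/8}\le T-1$. By \eqref{eqn:speed} there is $t_0\in[\tau+\delta,\tau+\delta+4/\log N]$ with $\Theta_N(t_0)\in\pi\Z$. Since $N$ is good and $\Theta_N'=O(\log M)$, we have $\dist(t_0,\Sigma)\ge2\delta$. So Lemma \ref{lem:stable} applies throughout
$$J=[t_0-\delta,t_0+\delta]\subset[\tau,\tau+5/\log g].$$

\noindent{\em Matching at $y=2$.} For $t\in J$, define
$$f_t(y)=\frac{\sqrt{N/\pi}}{2|\cc(t)|}\,\varphi_t(r(y)),\qquad\beta_t(y)=\sqrt y\cos\big(t\log y+\theta(t)-\Theta_N(t)\big).$$
At $y=2$ we have $r=\log(N/\pi y)+O(N^{-2})$ and $r'(y)=-1/y+O(N^{-2})$. The expansion \eqref{eqn:hc}, differentiated term by term, therefore shows that $f_t(2)$ and $f_t'(2)$ differ from $\beta_t(2)$ and $\beta_t'(2)$ by $O(T^2N^{-2})$. A direct computation gives $\alpha_t\beta_t'-\alpha_t'\beta_t=t\sin\Theta_N(t)$. Together with Lemma \ref{lem:stable}(2), this yields
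$$W(t):=\alpha_t(2)f_t'(2)-D(t)f_t(2)=t\sin\Theta_N(t)+O(T^{-5}).$$
By \eqref{eqn:speed}, the main term has opposite signs at the two ends of $J$, and its modulus there is at least $\delta=T^{-3}$. As $W$ is continuous, it vanishes at some $t\in J$. Fix this $t$. There is then $a\in\R$ with
\begin{equation}\label{eqn:match}
af_t(2)=\alpha_t(2),\qquad af_t'(2)=D(t).
\end{equation}
Moreover $a^2=1+o(1)$. Indeed, $\dist(\Theta_N(t),\pi\Z)=o(1)$, so the vectors $(\alpha_t(2),D(t)/t)$ and $(f_t(2),f_t'(2)/t)$ agree up to sign and an error $o(1)$, and their lengths are bounded away from zero.\\

\noindent{\em The eigenfunction.} Let $U=\Pi u_t+af_t\,1_{y>2}$. By the first equation in \eqref{eqn:match}, $U$ has no jump across $y=2$, so $U\in H^1(\T_N)$. Let $v$ be smooth on the closed triangle $\T_N$, and let $\tilde v\in\V$ be $v$ with its constant term replaced by $\bar v(2)$ for $y>2$. On $y>2$ the constant and nonconstant parts are orthogonal for both forms. Also $f_t''=-\lambda m_Nf_t$ there, and $f_t'\to0$ as $y\to\infty$. Hence
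\begin{align*}
\int_FA_N\nabla U\cdot\nabla v-\lambda\int_Fm_NUv&=B_N(u_t,\tilde v)+\frac a2\int_2^\infty\big(f_t'\bar v'-\lambda m_Nf_t\bar v\big)\,dy\\
&=\tfrac12\big(D(t)-af_t'(2)\big)\bar v(2)=0.
\end{align*}
So $U$ is a Neumann eigenfunction of $\T_N$. Its pullback $\Psi$ is an eigenfunction of $X$ with frequency $t$.\\

\noindent{\em Normalization.} The radial part of $\Psi$ on $B(o,\rho_N)$ is $af_t$, so
$$\Psi(o)^2=\frac{a^2N}{4\pi|\cc(t)|^2}=\frac{a^2N}4\,t\tanh(\pi t).$$
By Lemma \ref{lem:radial}, this radial part has mass $\frac12a^2N(\log N+O(1))$. The remainder of $\Psi$ is orthogonal to it and consists of $2N$ copies of $\Pi u_t$. By Lemma \ref{lem:stable}(3) it has mass $\frac12N(\theta'(t)+O(1))$. Thus
$$\|\Psi\|_2^2=(1+o(1))\,\tfrac12N\log(gt),$$
and $\psi=\Psi/\|\Psi\|_2$ satisfies \eqref{eqn:peak}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:pairing}}\label{sec:pairing}
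\noindent{\em Graph-Theoretic Terminology.} An \emph{oriented cubic graph} is a $3$-regular graph with a cyclic order of the edges at each vertex. A \emph{dart} is a directed edge. A \emph{path} is a non-backtracking sequence of darts. It turns left or right at each step, which defines a word in the matrices
$$L=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad R=\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$
A \emph{face} is a cycle of darts traced by always turning left. If the graph has $N$ darts and a single face, label the sides of $P_N$ by the darts in order and glue each side to its reverse. Three corners meet at each vertex, so the result is a closed oriented hyperbolic surface. Its Euler characteristic is $N/3-N/2+1$, so its genus is $(N+6)/12$.

The \emph{height} of a word, or of a path, is the largest entry of the corresponding matrix product. We need three facts.
\begin{itemize}
\item Deleting letters does not increase the height, since $L,R\ge I$ entrywise.
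\item Reversing a path transposes its matrix, and so preserves the height.
\item At most $4K^2$ words have height at most $K$. Indeed, a word $w$ is recovered from the vector $(1,1)w$ by the Euclidean algorithm.
\end{itemize}
Call the graph \emph{$K$-simple} if no path with a nonempty word of height at most $K$ begins and ends on the same edge. Two edges are \emph{linked} if a path of height at most $K$ begins on one and ends on the other; in particular every edge is linked to itself. Two edges are \emph{close} if both are linked to a common edge. An edge is close to at most $(8K^2)^2=64K^4$ edges.

Given darts $x,x'$ on distinct edges $e,e'$, an \emph{insertion} subdivides $e$ and $e'$ and joins the two new vertices by a new edge, attached on the left of $x$ and on the left of $x'$. It adds six darts. If $x$ and $x'$ lie in different faces, it merges those faces. If they lie in the same face, it splits that face in two at $x$ and $x'$.

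\begin{claim}\label{cl:insert}
An insertion on edges that are not close preserves $K$-simplicity.
\end{claim}
\begin{proof}
Let $z$ be the new edge. A path avoiding $z$ becomes a path in the old graph when the new vertices are erased. This only deletes letters, so the height does not increase. Suppose a path with a nonempty word of height at most $K$ begins and ends on the same edge of the new graph.

If it avoids $z$, then it passes through an old vertex, and its image contradicts $K$-simplicity. If it uses $z$ at least twice, consider the part strictly between two consecutive uses. This part passes through an old vertex, and begins and ends on halves of $e$ or $e'$. So it either contradicts $K$-simplicity or links $e$ to $e'$. If it uses $z$ exactly once, then $z$ is neither its first nor its last edge. The parts before and after $z$ then link $e$ and $e'$ to a common edge. Each case is impossible.
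\end{proof}

Let $\mathbb T\subset\Hh$ be the trivalent tree formed by the $\PSL_2(\Z)$-translates of the unit circular arc from $e^{2\pi i/3}$ to $e^{\pi i/3}$. Taking this arc as the base dart identifies the darts of $\mathbb T$ with $\PSL_2(\Z)$. The path with word $w$ leads from the dart $\gamma$ to $\gamma w$, and the reverse of $\gamma$ is $\gamma S$, where $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

\begin{claim}\label{cl:graph}
For large $g$ there are a prime $p\sim(24g)^{1/3}$ and a $\sqrt p$-simple oriented cubic graph $G$ with $N=12g-6$ darts and one face, with the following property. For every function $\phi$ on its vertices there is $m\in\R$ such that
\begin{equation}\label{eqn:poincare}
\sum_v(\phi(v)-m)^2\le C\sum_{uv\in E(G)}(\phi(u)-\phi(v))^2,
\end{equation}
where $C$ is an absolute constant.
\end{claim}
\begin{proof}
Let $p$ be the largest prime with $g_p:=(p+6)(p^2-1)/24\le g$. By the prime number theorem, $g-g_p=o(g)$. Put $K=\sqrt p$, so that every edge is close to $O(p^2)=o(N)$ edges.

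We start from the quotient $G_p$ of $\mathbb T$ by the principal congruence subgroup of level $p$. Its darts are the $p(p^2-1)/2$ elements of $\PSL_2(\mathbb F_p)$, and it has $(p^2-1)/2$ faces, each of length $p$. A nonempty word congruent to $\pm I$ or $\pm S$ modulo $p$ has an entry at least $p-1$, so $G_p$ is $K$-simple. By Selberg's theorem, the Cayley graphs of $\PSL_2(\mathbb F_p)$ with respect to a fixed generating set of $\PSL_2(\Z)$ form an expander family \cite[Chapter 4]{lubotzky}. The graph $G_p$ arises from the Cayley graph for $S,(SL)^{\pm1}$ by contracting the triangles, so it satisfies \eqref{eqn:poincare}.

Any $k$ faces of $G_p$ touch at least $kp/2\ge k$ edges. By Hall's theorem we can therefore mark one dart in each face, with the marked darts on distinct edges. Call an edge \emph{fresh} if it is an edge of $G_p$ that carries no mark and has not been subdivided. We will make $o(N)$ insertions in all, so all but $o(N)$ edges are fresh at every stage. Each insertion is on edges that are not close, so $K$-simplicity is preserved by Claim \ref{cl:insert}.

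First we merge the faces, keeping an unused marked dart in every face. While there are at least two faces, let $x$ be an unused marked dart of a shortest face. The other faces contain at least half of the darts. So one of them contains a dart $x'$ whose edge is fresh and not close to the edge of $x$. Insert at $x,x'$. The merged face inherits the unused marked dart of the face of $x'$. After $(p^2-1)/2-1$ steps there is one face and there are $12g_p-6$ darts.

Next we repeat the following $g-g_p$ times. Choose two darts, on fresh edges that are not close, which divide the face into two arcs each having at least a third of its length. Insert there, splitting the face. Then choose a dart in each of the two faces, again on fresh edges that are not close, and insert there. Both choices are possible because only $o(N)$ darts are excluded. Each round restores a single face and adds $12$ darts.

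The final graph $G$ has $N$ darts. It is obtained from $G_p$ by subdividing each edge at most once and adding edges between the new vertices. Every edge of $G_p$ has become a path of length at most two, and every new vertex is adjacent to an old one. So \eqref{eqn:poincare} holds for $G$ with a larger constant.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pairing}]
Let $X$ be the surface obtained from the graph $G$ of Claim \ref{cl:graph}, and regard $G$ as the image of $\partial P_N$. Gluing $2N$ copies of $F$ in the same pattern gives a complete hyperbolic surface $X_\infty$ with one cusp. Its universal cover is $\Hh$, in which $G$ lifts to $\mathbb T$. The maps $\Phi_N$ combine into a homeomorphism $X_\infty\to X\setminus\{o\}$, which is $(1+O(1/N))$-bi-Lipschitz on the region $y\le\sqrt N$.\\

\noindent{\em Systole.} Suppose $X$ has a closed geodesic of length $s\le\frac14\log g$. The interior of $P_N$ is simply connected, so the geodesic meets $G$. On $G$ we have $r\ge\log N-O(1)$, so the geodesic stays in the region $y=O(e^{s/2})$, and hence in $y\le\sqrt N$. It therefore gives a noncontractible loop in $X_\infty$ of length $s+O(1)$, which we may take to be based at the midpoint of an edge $e$ of $G$.

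Lift the loop to $\Hh$. It joins the midpoints of two distinct lifts of $e$. After applying an element of $\PSL_2(\Z)$, the path in $\mathbb T$ between these lifts begins with the base dart. The two midpoints are then $i$ and $wi$, where $w$ is the word of the path. Since $G$ is $\sqrt p$-simple, $w$ has height greater than $\sqrt p$. The sum of the squares of the entries of $w$ equals $2\cosh\dist(i,wi)$, so
$$s\ge\log p-O(1)=\tfrac13\log g-O(1).$$
For large $g$ this is a contradiction.\\

\noindent{\em Spectral gap.} For a vertex $v$ of $G$, let $Q_v$ be the part with $y\le2$ of the six tiles at $v$. The sets $Q_v$, and the sets $Q_u\cup Q_v$ for adjacent $u,v$, are uniformly bi-Lipschitz to two fixed connected Lipschitz domains. Let $\phi$ be smooth on $X$, and let $\phi_v$ be its mean on $Q_v$. The Poincar\'e inequalities on these domains give
$$\int_{Q_v}(\phi-\phi_v)^2=O\Big(\int_{Q_v}|\nabla\phi|^2\Big),\qquad(\phi_u-\phi_v)^2=O\Big(\int_{Q_u\cup Q_v}|\nabla\phi|^2\Big).$$
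By \eqref{eqn:poincare}, after subtracting a constant from $\phi$ we have $\int_Q\phi^2=O(\int_X|\nabla\phi|^2)$, where $Q=\bigcup_vQ_v$. The trace inequality on each $Q_v$ gives the same bound for $\int_{\partial B}\phi^2$, where $B=B(o,\rho_N)=X\setminus Q$.

Along each radius of $B$, integration by parts gives
$$\int_0^{\rho_N}\phi^2\sinh r\,dr\le\int_0^{\rho_N}\phi^2\cosh r\,dr=\phi(\rho_N)^2\sinh\rho_N-2\int_0^{\rho_N}\phi\,\partial_r\phi\,\sinh r\,dr.$$
Using $2|\phi\,\partial_r\phi|\le\frac12\phi^2+2(\partial_r\phi)^2$ and integrating over the angle, we obtain
$$\int_B\phi^2\le2\int_{\partial B}\phi^2+4\int_B|\nabla\phi|^2.$$
Altogether $\int_X\phi^2=O(\int_X|\nabla\phi|^2)$ with an absolute constant, so $\lambda_1(X)\ge c$.
\end{proof}

\subsection{Larger frequencies: a limitation of the method}
We have not optimized the constants $\frac14$ and $\frac18$. Some polynomial restriction on $t$ is nevertheless built into the proof, since $\T_N$ differs from the modular triangle by $N^{-2}$ and this difference must be small on the scale of a wavelength. We do not know whether Theorem \ref{thm:ub} is sharp when $t$ exceeds every power of $g$. That range is the one relevant to a fixed surface.

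\end{document}
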